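\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\def\ep{\epsilon}
\def\pa{\partial}
\def\la{\lambda}
\def\ka{\kappa}
\def\al{\alpha}
\def\om{\omega}
\def\La{\Lambda}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\A{\mathbb{A}}
\def\K{\mathbb{K}}
\def\h{\mathfrak{h}}
\def\ii{\mathrm{i}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\cY{\mathcal{Y}}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The Frobenius manifolds of bihamiltonian lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

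\begin{abstract}
We classify the irreducible semisimple Frobenius manifolds, of dimension at least two, that are dispersionless limits of bihamiltonian differential-difference equations with nonzero central invariants. They are spaces of lines in the quotient of a torus by a Weyl group, and they form four series and five exceptional cases. The Dubrovin--Zhang hierarchy itself contains a differential-difference equation, up to a Miura transformation, exactly when the root system is of type $A$, $D$ or $E$. We recover the root system from the dispersion relation of a single flow. Conversely, we use $q$-characters to realize every manifold in the list by a lattice with polynomial Poisson brackets and flows.
\end{abstract}
\maketitle

\section{Introduction}

The Toda lattice is a differential-difference equation whose continuum limit is governed by a two-dimensional Frobenius manifold, the quantum cohomology of $\C P^1$. Once the shift operator is written as $\La=e^{\ep\pa_x}$ and logarithmic flows are added \cite{cdz}, its hierarchy becomes the one that Dubrovin and Zhang \cite{dz01} attach to this manifold. Carlet \cite{ca} extended the construction to the Lax operators
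\begin{equation}\label{lax}
L=\La^{N}+u_{N-1}\La^{N-1}+\dots+u_{-N'}\La^{-N'},
\end{equation}
and found in the limit the orbit spaces of the extended affine Weyl groups of type $A$ \cite{dz98}.

Every semisimple Frobenius manifold has a Dubrovin--Zhang hierarchy, but its equations are defined only as formal series in $\ep$. Much work has gone into finding closed forms for relatives of \eqref{lax}. The bigraded hierarchy was related to orbifold projective lines in \cite{mt,cl}, and its central invariants are computed in \cite{lqw}. Hirota equations for Fano and elliptic orbifold lines are the subject of \cite{mst,mi}, and a Lax form in type $D$ is given in \cite{cm}. The dispersionless hierarchies of all the groups of \cite{dz98} are described in \cite{bg}. Each of these works starts from a given manifold or a given equation. To our knowledge the converse question has remained open: which Frobenius manifolds come from a lattice at all?

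Here we answer this question. Let $R$ be an irreducible reduced root system of rank $r$, and let $\chi_1,\dots,\chi_r$ be its fundamental characters. For a set $S$ of vertices of the Dynkin diagram consider the space of parametrized lines
\begin{equation}\label{lines}
\chi_i=a_i-\la b_i\quad(i=1,\dots,r),\qquad b_i=0\ \text{ for } i\notin S .
\end{equation}
This space carries a Frobenius structure, whose canonical coordinates are the values of $\la$ at which the line meets the discriminant, in the following cases (vertices are numbered as in \cite{bo}):
\begin{equation}\label{list}
\begin{array}{ll@{\qquad}ll}
A_r\ (r\geq1): & S=\{k,\dots,l\}, & E_6,E_7,E_8: & S=\{4\},\\
B_r\ (r\geq3): & S=\{k,\dots,r-1\}, & F_4: & S=\{2\},\\
C_r\ (r\geq2): & S=\{k,\dots,r\}, & G_2: & S=\{2\}.\\
D_r\ (r\geq4): & S=\{k,\dots,r-2\}, & &
\end{array}
\end{equation}
In the classical types $S$ is any nonempty interval of the indicated form.

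Our main result, Theorem \ref{main}, says that \emph{an irreducible semisimple Frobenius manifold of dimension at least two is the limit of a bihamiltonian lattice with nonzero central invariants if and only if it belongs to this list}. Its Dubrovin--Zhang hierarchy is a lattice hierarchy if and only if, in addition, $R$ is simply laced. For the necessity it is enough that one flow be a differential-difference equation. We assume no Lax pair, no polynomiality and nothing about the monodromy. The cases in which $S$ is a single vertex are exactly those of \cite{dz98}, so the theorem also explains the choice of vertex made there.

The proof rests on the fact that the wave number of a small wave, viewed as a function of the parameter $\la$ of the Poisson pencil, is a period of the Frobenius manifold. On a lattice the exponential of the wave number is algebraic in $\la$, and this forces the monodromy of the periods to be an affine Weyl group. A system with $n$ fields has only $n$ waves of a given wave number. Comparing this bound with a count of parameters gives \eqref{list}.

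Several ingredients are known. The Miura invariance of the eigenvalues of symbols is used in \cite{dlz08,al}, and the description of the monodromy of periods by reflections is due to Dubrovin \cite{du96,du99}. Our lattices are built from the $q$-deformed $\cW$-algebras of Frenkel and Reshetikhin \cite{fr98,fr99}, with the help of a theorem of Frenkel and Mukhin \cite{fm}. Many of the manifolds \eqref{list} are themselves familiar (see Example \ref{known}).

We classify manifolds, and do not list all the values of the central invariants that a lattice over a given manifold can have. The unit of a Frobenius manifold is always assumed to be flat, so pencils such as that of the Ablowitz--Ladik lattice are outside our scope.

Section 2 contains the definitions and the statement of the theorem. In Section 3 we express the dispersion relation through periods. In Section 4 we determine their monodromy and prove that the list is complete. In Section 5 we construct the Poisson brackets and the Hamiltonians of the lattices, and in Section 6 we compute their dispersionless limits and central invariants.

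\section{Lattices and root systems}

We first explain what it means for a formal hierarchy to be a lattice. We then introduce the manifolds of the list and state the classification.

Let $M$ be a complex semisimple Frobenius manifold of dimension $n\geq2$. All our statements are local, in the sense that $M$ may be replaced by a nonempty open subset. In canonical coordinates $u_1,\dots,u_n$, which we take pairwise distinct, the metric, the unit and the Euler field are
\[
\eta=\sum_j f_j\,du_j^2,\qquad e=\sum_j\pa_j,\qquad E=\sum_j u_j\pa_j,
\]
where $\pa_j=\pa/\pa u_j$ and
\begin{equation}\label{egorov}
\pa_jf_l=\pa_lf_j,\qquad e(f_j)=0,\qquad E(f_j)=-d\,f_j .
\end{equation}
Conversely, a flat diagonal metric satisfying \eqref{egorov} defines a Frobenius manifold of charge $d$ \cite[Lecture 3]{du96}. The contravariant metrics $g_\la=\diag((u_j-\la)/f_j)$ form a flat pencil. We denote by $\nabla$ the Levi-Civita connection of $g_\la$. The manifold is \emph{irreducible} if the indices cannot be split into two nonempty sets so that $\pa_jf_l\equiv0$ whenever $j$ and $l$ lie in different sets.

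We work with power series in $\ep$ in which the coefficient of $\ep^m$ is a differential polynomial, or a differential operator, containing exactly $m$ derivatives in $x$. The dependence on $u$ is holomorphic. A \emph{Miura transformation} is a change of dependent variables of this form with invertible leading term. A \emph{deformation} of $M$ is a pencil $P_\la=P_2-\la P_1$ of Hamiltonian operators of this form whose leading term is $\ep$ times the hydrodynamic operator of $g_\la$. A \emph{flow} of the deformation is an equation
\begin{equation}\label{flow}
\ep u_t=F,\qquad F=\ep V(u)u_x+O(\ep^2),
\end{equation}
with $V\not\equiv0$, that preserves both $P_1$ and $P_2$.

The \emph{symbol} of an operator is obtained by setting $u_x=u_{xx}=\dots=0$ and $\ep\pa_x=\ka$. Let $\sigma_1,\sigma_2$ be the symbols of $P_1,P_2$. The roots of $\det(\sigma_2-\la\sigma_1)$ are Miura invariant and, by skew-symmetry, even in $\ka$. They have the form
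\begin{equation}\label{roots}
\la_i(u,\ka)=u_i+\frac{3c_i}{f_i}\,\ka^2+O(\ka^4).
\end{equation}
The \emph{central invariant} $c_i$ depends only on $u_i$, and two deformations with the same central invariants are Miura equivalent \cite{lz,dlz06,dlz08}. We call a deformation \emph{dispersive} if the $c_i$ do not vanish. The Dubrovin--Zhang hierarchy consists of flows of the \emph{topological} deformation, which has all $c_i=1/24$ \cite{lwz}.

\begin{defi}\label{deflat}
Fix $h\in\C^*$. A \emph{lattice function} is a holomorphic function of finitely many shifts $w(x+mh\ep)$, $m\in\Z$, of the dependent variables $w$. A flow is a \emph{lattice flow} if, for some $h$ and after a Miura transformation, the components of $F$ are lattice functions. A deformation is a \emph{lattice pencil} if, for some $h$ and after a Miura transformation, the entries of $P_1$ and $P_2$ are finite sums of terms $F_1\,\varrho(\La^h)F_2$, with $F_1,F_2$ lattice functions and $\varrho$ a rational function regular at $1$.
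\end{defi}

Rational functions are allowed in order to include the second bracket of \cite{ca} as it stands.

Now let $R\subset\h^*$ be a reduced root system of rank $r$, with simple roots $\al_i$, fundamental weights $\om_i$, Weyl group $W$ and coroot lattice $Q^\vee$. Put $\rho=\sum\om_i$ and $\T=\h/2\pi\ii Q^\vee$. The ring $\C[\T]^W$ is freely generated by any invariants $\chi_1,\dots,\chi_r$ such that $\chi_i$ is $e^{\om_i}$ plus terms lower in the dominance order. We write
\[
\prod_{\al\in R}(1-e^\al)=\Delta(\chi_1,\dots,\chi_r).
\]
For a dominant rational coweight $\nu$ we set
\[
\nu_i=\om_i(\nu),\qquad J=\{j:\al_j(\nu)=0\},\qquad \chi_i^0(t)=\lim_{\la\to\infty}\la^{-\nu_i}\chi_i(\la^\nu t).
\]
Let $R_J$ be the root system with basis $\{\al_j\}_{j\in J}$, and $W_J$ its Weyl group. For $k\notin J$ the function $e^{-\om_k}\chi^0_k$ is a $W_J$-invariant polynomial in the $e^{-\al_j}$, $j\in J$. Applying the longest element of $W_J$ we see that it is constant, so that
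\begin{equation}\label{mono}
\chi_k^0=e^{\om_k}\qquad (k\notin J).
\end{equation}

The next lemma is a version of the duality of degrees in \cite{dz98} and of Kottwitz's formula for the defect \cite{ko}.

\begin{lemma}\label{frac}
Suppose that $\nu_k\in\Z$ for all $k\notin J$, and let $s$ be the number of integers among $\nu_1,\dots,\nu_r$. Then
$2\rho(\nu)=2\sum_i\lfloor\nu_i\rfloor+r-s$.
\end{lemma}

\begin{proof}
The vector $\nu'=\sum_{j\in J}\nu_j\al_j^\vee$ is congruent to $\nu$ modulo $Q^\vee$. It is therefore an integral coweight of $R_J$, and $W_J$ fixes it modulo $Q^\vee$. The longest element of $W_J$ sends $\al_j^\vee$ to $-\al_{j^*}^\vee$, for an involution $j\mapsto j^*$ of $J$. Hence $\nu_j+\nu_{j^*}\in\Z$, and the fractional parts of the $\nu_i$ add up to $(r-s)/2$.
\end{proof}

\begin{defi}
Let $R$ be irreducible. A dominant rational coweight $\nu$ is \emph{admissible} if $0<\nu_i\leq1$ for all $i$, and $\nu_k=1$ for $k\notin J$. We put $S=\{i:\nu_i=1\}$ and $s=|S|$.
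\end{defi}

The set $S$ determines $\nu$, because $\al_j(\nu)=0$ for $j\notin S$. By Lemma \ref{frac} we have $2\rho(\nu)=r+s$.

\begin{prop}
Up to the symmetries of $D_4$, the sets $S$ of the admissible coweights are those in \eqref{list}.
\end{prop}

\begin{proof}
In type $A$ the sequence $0,\nu_1,\dots,\nu_r,0$ is concave and bends only at its maximal height $1$. So $S$ is an arbitrary interval.

In types $B$, $C$, $D$ write $\nu=(x_1,\dots,x_r)$ in the usual coordinates, so that $\nu_i=x_1+\dots+x_i$ at the non-spinor vertices. If some spinor vertex lies outside $J$, then $\sum|x_i|=2$. Let $k$ be the first vertex outside $J$. If $k$ is a spinor vertex, then $x_1=\dots=x_{r-1}\geq2/r$, and the conditions $\nu_i\leq1$ leave only $\nu=(\frac12,\frac12,\frac12,\pm\frac12)$ in $D_4$. These are equivalent to $(1,0,0,0)$ by triality.

Otherwise $x_1=\dots=x_k=1/k$, and we claim that the other coordinates vanish. If $k+1$ is a non-spinor vertex, this follows from $\nu_{k+1}\leq1$. If it is a spinor vertex, then $k\geq2$ and at most two coordinates remain, both of modulus less than $1/2$. Thus $\sum|x_i|<2$, the spinor vertices lie in $J$, and the claim follows again. All the resulting coweights are admissible.

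In the exceptional types the tables of \cite{bo} show that all the columns of the matrix $((\om_i,\om_k))$ attain a strict maximum in the same row $k_0$, the one indicated in \eqref{list}. Hence $S=\{k_0\}$, and $\nu$ is the multiple of $\om_{k_0}^\vee$ with $\nu_{k_0}=1$.
\end{proof}

We normalize the invariant form so that the short roots have $(\al,\al)=2$.

\begin{defi}\label{defM}
For admissible $\nu$, let $M(R,\nu)$ be the space of generic lines \eqref{lines}. Its dimension is $n=r+s$. Let $u_1,\dots,u_n$ be the zeros of $\Delta(a-\la b)$, and put $\eta=\sum f_j\,du_j^2$ with
\begin{equation}\label{metric}
f_j=\frac1{8(\al,\al)}\lim_{\la\to u_j}\frac{\big(e^\al(t(\la))-1\big)^2}{\la-u_j}.
\end{equation}
Here $t(\la)\in\T$ is a lift of the line, and $\al$ is a root with $e^\al(t(u_j))=1$.
\end{defi}

We prove in Section 6 that the $u_j$ are local coordinates and that $\eta$ defines a Frobenius manifold. The choice of the $\chi_i$ does not matter. Indeed, give $\chi_i$ the degree $\nu_i$. A change of generators does not raise degrees, so it is linear with constant coefficients in the $\chi_i$ with $i\in S$, and it preserves the family \eqref{lines}.

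\begin{exam}\label{known}
For $S=\{k\}$ the functions $a_ib_k^{-\nu_i}$ and $\log b_k$ identify $M(R,\nu)$ with the orbit space of \cite{dz98}, as one sees from the intersection form and the unit computed in Section 6. In the simply laced case this is the quantum cohomology of a Fano orbifold line \cite{ro}.

In type $A$ the characteristic equation of $t(\la)\in SL_{r+1}$ is linear in $\la$. It expresses $\la$ as a rational function of the eigenvalue, with poles of order $k$ at $\infty$ and $r+1-l$ at $0$, and with $s-1$ further simple poles. For $s=1$ this is the symbol of \eqref{lax}, and for $s=2$ it is the superpotential of \cite{zu}. The other classical types lead to functions invariant under inversion, as in \cite{dszz}. None of these identifications is used in the proofs.
\end{exam}

\begin{thm}\label{main}
For an irreducible semisimple Frobenius manifold $M$ of dimension $n\geq2$ the following conditions are equivalent.
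\begin{enumerate}
\item[(i)] Some dispersive deformation of $M$ has a lattice flow.
\item[(ii)] Some dispersive deformation of $M$ is a lattice pencil.
\item[(iii)] Up to a constant factor in the metric, $M$ is locally isomorphic to one of the manifolds $M(R,\nu)$.
\end{enumerate}
The equivalence remains true if one requires the deformation in {\rm(i)} and {\rm(ii)} to be the topological one, and $R$ in {\rm(iii)} to be simply laced.

A deformation as in {\rm(i)} or {\rm(ii)} has constant central invariants. When {\rm(iii)} holds, the deformation and the variables can be chosen, in both versions, so that $P_1$, $P_2$ and infinitely many flows involve finitely many shifts and have polynomial coefficients.
\end{thm}

The proof occupies the rest of the paper.

\section{The dispersion relation}

We fix a dispersive deformation of $M$ and show that the inverse functions of the series \eqref{roots} are periods. We then find what the presence of a lattice implies for them.

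Let $\cO$ be the ring of holomorphic functions on a small polydisc in $M$. Fix an index $i$ and put
\[
y_j=-\frac{\pa_j\la_i}{\pa_\ka\la_i},\qquad D_j=\pa_j+y_j\pa_\ka .
\]
The series $y_j\in\cO((\ka))$ are odd and have at most a simple pole, and $y_i$ does have a pole. If we solve $\la=\la_i(u,\ka)$ for $\ka$, we obtain an odd power series $\ka_i(u,\la)$ in $\zeta=(\la-u_i)^{1/2}$. The $D_j$ are the derivatives at fixed $\la$, and $y_j=D_j\ka_i$.

Since the $u_j$ are distinct, there are $G,H\in GL_n(\cO((\ka)))$, with $G=1+O(\ka)$, such that
\[
G(\sigma_2-\la\sigma_1)H=\diag(\la_j-\la).
\]
The following is a form of Whitham's law of conservation of waves \cite{wh}.

\begin{lemma}\label{waves}
Let an equation of the form \eqref{flow}, possibly depending polynomially on $\la$, preserve $P_\la$. Let $\sigma_F$ be the symbol of the linearization of $F$, and let $\varpi_i$ be the $(i,i)$ entry of $G\sigma_FG^{-1}$ at $\la=\la_i$. Then, at $\la=\la_i$, the other entries of the $i$-th row vanish, and
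\begin{equation}\label{cons}
\sum_jy_jV_{jl}=D_l\varpi_i\qquad(l=1,\dots,n).
\end{equation}
\end{lemma}

\begin{proof}
Consider the series $\sum\ep^mB_m$, where $B_m$ is a polynomial of differential degree $m$ in $u_x,u_{xx},\dots$ with coefficients in $\cO((\ka))[\la]$. They form a ring under the product
\[
B\circ C=\sum_{m\geq0}\frac{\ep^m}{m!}\,\pa_\ka^mB\;\pa_x^mC ,
\]
which extends the composition of our operators. The matrices $G$ and $H$ are invertible over this ring.

The hypothesis reads $\ep\pa_tP_\la=F'\circ P_\la+P_\la\circ F'^*$, where $F'$ is the linearization. So $\tilde P=G\circ P_\la\circ H$ satisfies
\[
\ep\pa_t\tilde P=B\circ\tilde P+\tilde P\circ C
\]
for some $B$ and $C$, with $B_0=G\sigma_FG^{-1}$. At order $\ep^0$ we get
\[
(B_0)_{jl}(\la_l-\la)+(\la_j-\la)(C_0)_{jl}=0 .
\]
Hence $\beta:=(B_0)_{ii}=-(C_0)_{ii}$, and $(B_0)_{ij}=(C_0)_{ji}=0$ at $\la=\la_i$ for $j\neq i$. Now take the $(i,i)$ entry at order $\ep^1$ and set $\la=\la_i$. The terms containing $B_1$, $C_1$ and $\tilde P_1$ drop out, and we are left with
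\[
\pa_t\la_i=\pa_\ka\beta\,\pa_x\la_i-\pa_\ka\la_i\,\pa_x\beta,\qquad u_t=Vu_x .
\]
By the chain rule the right side is unchanged when $\beta$ is replaced by $\varpi_i=\beta|_{\la=\la_i}$. Division by $-\pa_\ka\la_i$ gives \eqref{cons}.
\end{proof}

A \emph{period} is a function $p(u,\la)$ with $\nabla dp=0$ and $(\pa_\la+e)p=0$. In other words, it is a flat function of $g_0$ evaluated at $(u_1-\la,\dots,u_n-\la)$. Germs of periods form a space $\cE$ of dimension $n+1$, containing the constants. The pairing $\langle p,p'\rangle=g_\la(dp,dp')$ takes constant values on $\cE$. Writing out the Christoffel symbols and using \eqref{egorov}, we find
\begin{equation}\label{fuchs}
(u_j-\la)\,\pa_\la\pa_jp=\frac12\pa_jp+\sum_{l\neq j}(u_l-u_j)\frac{\pa_lf_j}{2f_l}\,\pa_lp .
\end{equation}
This is a Fuchsian system for $dp$. Its residue at $\la=u_j$ has rank one and trace $-1/2$.

\begin{prop}\label{periods}
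The series $p_i=c_i(\la)^{1/2}\,\ka_i(u,\la)$ converges and is a period, with $\langle p_i,p_i\rangle=-1/12$. The monodromy of $\cE$ around $\la=u_i$ is the orthogonal reflection in $p_i$.
\end{prop}

\begin{proof}
Apply Lemma \ref{waves} to the Hamiltonian equation of $\int\phi(u)\,dx$ with respect to $P_\la$, where $\phi$ is arbitrary. Here $V_{jl}=\nabla^j\nabla_l\phi$, so the $1$-form $\sum y_j\nabla^j\nabla_l\phi\,du_l$ is closed at fixed $\la$. Since $\nabla$ is flat, this means that the Hessians of $\ka_i$ and of $\phi$ commute as endomorphisms. At any point we can take $d\phi=0$ and prescribe the second derivatives of $\phi$ freely. Hence the Hessian of $\ka_i$ is a scalar $\gamma\in\cO((\ka))$.

As $n\geq2$, flatness gives $D_j\gamma=0$ for all $j$. The series $\gamma$ is odd. If it were nonzero, of order $m$, then $D_i\gamma$ would have order exactly $m-2$. Thus $\nabla d\ka_i=0$, and so $\nabla dp_i=0$.

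Next, a nonzero odd Laurent series in $\zeta$ with vanishing Hessian has order one. Indeed, $\Gamma^i_{ii}=\frac12\zeta^{-2}+O(1)$ and $\Gamma^j_{ii}=O(\zeta^{-2})$, so the equation $\nabla_i\nabla_ip=0$ for a series of order $m$ gives $m(m-1)=0$ at the lowest order.

By \eqref{roots} we have $p_i=(f_i/3)^{1/2}\zeta+O(\zeta^3)$. The field $\pa_\la+e$ preserves $g_\la$, $\zeta$ and $f_i$. So $(\pa_\la+e)p_i$ is odd, has vanishing Hessian and is $O(\zeta^3)$, and therefore it is zero. Consequently $dp_i$ is a formal solution of \eqref{fuchs} at a regular singular point, and it converges. Letting $\la\to u_i$ we get $\langle p_i,p_i\rangle=-1/12$.

Finally, by the form of the residue, $\cE$ is the direct sum of $\C p_i$ and of the periods holomorphic at $\la=u_i$. The monodromy acts on the two summands by $-1$ and $1$, and it preserves the pairing.
\end{proof}

Let $\cM$ be the field of fractions of $\cO$, and put $\K=\cM(e^{h\ka})\subset\cM((\ka))$. The derivations $\pa_j$ and $\pa_\ka$ preserve $\K$, and hence every algebraic extension of $\K$. The element $\ka$ is transcendental over $\K$.

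\begin{prop}\label{rational}
Let $M$ be irreducible. If the deformation is a lattice pencil or has a lattice flow, with step $h$, then
\begin{equation}\label{rat}
\prod_{j=1}^n(\la-\la_j)\in\K[\la],
\end{equation}
and the central invariants are constant.
\end{prop}

\begin{proof}
For a lattice pencil \eqref{rat} is clear, since the product equals $\pm\det(\sigma_2-\la\sigma_1)/\det\sigma_1$.

Suppose that there is a lattice flow. It does not depend on $\la$, so Lemma \ref{waves} gives $G\sigma_FG^{-1}=\diag(\varpi_j)$, and in particular $V=\diag(V_j)$. Miura transformations act on $\sigma_F$ by conjugation. Hence $\varpi_1,\dots,\varpi_n$ are all the roots of a polynomial over $\K$. Equation \eqref{cons} becomes
\begin{equation}\label{yj}
(V_j-\pa_\ka\varpi_i)\,y_j=\pa_j\varpi_i .
\end{equation}

None of the $y_j$ is zero. Indeed, if $y_j=0$ and $y_l\neq0$, then $\nabla_ly_j=0$ gives $\pa_jf_l=0$. Since $y_i\neq0$, the manifold would be reducible. None of the factors $V_j-\pa_\ka\varpi_i$ is zero either. Otherwise $\varpi_i=V_j\ka$, which is algebraic over $\K$ only if it vanishes, and then \eqref{yj} would give $V=0$. So \eqref{yj} expresses $y=(y_j)$ as a differential rational function of $\varpi_i$, by a formula that does not depend on $i$.

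In a flat pencil the contravariant Christoffel symbols are linear in $\la$. Raising an index in $\nabla d\ka_i=0$, we obtain a matrix equation
\[
\mathsf H_2(y)=\la_i\,\mathsf H_1(y).
\]
Here $\mathsf H_1(y)$ and $\mathsf H_2(y)$ are the contravariant derivatives of $y$ for the metrics of $P_1$ and $P_2$, computed with $D_l=\pa_l+y_l\pa_\ka$. We have $\mathsf H_1(y)\neq0$, because $D_iy_i$ has a pole of order three. Thus $\la_i\in\K(\varpi_i)$.

A $\K$-embedding of $\K(\varpi_i)$ in an algebraic closure of $\cM((\ka))$ sends $\varpi_i$ to some $\varpi_j$ and commutes with the derivations. By the formulas just obtained, it sends $\la_i$ to $\la_j$. The $\la_j$ are distinct and the set they form is closed under conjugation, which proves \eqref{rat}.

In both cases $\la_i$ is now algebraic over $\K$. So are the $y_j$, and so are $c_i(\la_i)=-1/(12\,g_\la(y,y))$ and $c_i'(\la_i)$. By Proposition \ref{periods},
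\[
\frac1{\pa_\ka\la_i}+\sum_jy_j=(\pa_\la+e)\ka_i=-\frac{c_i'(\la_i)}{2c_i(\la_i)}\,\ka .
\]
Since $\ka$ is transcendental, $c_i'=0$.
\end{proof}

\section{The monodromy group}

We keep the hypotheses of Proposition \ref{rational} and deduce condition (iii) of the theorem. The root system will come from the monodromy of the periods, and the coweight from their growth at infinity.

The $\ka_i$ are now periods, with $\langle\ka_i,\ka_i\rangle=-1/(12c_i)$. Let $\Phi\subset\cE$ be the set of all their analytic continuations in $\la$ to a base point. Clearing denominators in \eqref{rat} gives a polynomial $\mathsf D(u,z,\la)\in\cO[z,\la]$, of degree $n$ in $\la$, such that
\begin{equation}\label{curve}
\mathsf D\big(u,e^{h\varphi(u,\la)},\la\big)=0\qquad(\varphi\in\Phi).
\end{equation}
In particular $\Phi$ is finite modulo $\frac{2\pi\ii}h\Z$.

Let $\cE_0$ be the span of $\Phi$ and of the constants, and let $\h^*=\cE_0/\C$. We view $\cE_0$ as the space of affine functions on
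\[
\A=\{\xi\in\cE_0^*:\xi(1)=1\},
\]
an affine space over $\h$. Evaluation of periods defines a multivalued map $\xi(u,\la)\in\A$. By Proposition \ref{periods} its monodromy group $\cW$ is generated by reflections in the hyperplanes $\varphi=0$, $\varphi\in\Phi$.

\begin{prop}\label{weyl}
There are an origin in $\A$ and a reduced root system $R\subset\h^*$ such that $\cW=W\ltimes2\pi\ii Q^\vee$. Every $\varphi\in\Phi$ has the form
\begin{equation}\label{affroot}
\varphi=m(\al-2\pi\ii l),\qquad \al\in R,\quad l\in\Z,\quad hm\in\Q^*,
\end{equation}
and every pair $(\al,l)$ occurs.
\end{prop}

\begin{proof}
The image of $\Phi$ in $\h^*$ is finite and spans it, so the linear part $W$ of $\cW$ is finite. Let $\cW_0\subset\h$ be the subgroup of translations. For $v\in\cW_0$ and $\varphi\in\Phi$ we have $\varphi+\Z\,d\varphi(v)\subset\Phi$. Hence there is an integer $N>0$ such that
\begin{equation}\label{discrete}
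d\varphi(v)\in\frac{2\pi\ii}{hN}\Z\qquad(v\in\cW_0,\ \varphi\in\Phi).
\end{equation}

We claim that $\cW_0$ spans $\h$. Otherwise its annihilator is a nonzero $W$-submodule of $\h^*$. Averaging over $W$ kills every $d\varphi$, so $\h^*$ has no invariant vectors. Some generating reflection therefore acts nontrivially on the annihilator, which then contains the corresponding $d\varphi$. This $\varphi$ has finitely many branches. On the other hand, for generic $u$ the function $e^{h\varphi}$ is algebraic and nonconstant in $\la$, by \eqref{curve}. Winding around one of its zeros produces infinitely many branches of $\varphi$, a contradiction.

It follows from \eqref{discrete} that $\cW_0$ is a lattice in a real form $\h_\R$ of $\h$. The finite group $W$ has a fixed point in the real affine space $\A/\h_\R$, so $\cW$ preserves a real form of $\A$. There it is a discrete Euclidean reflection group whose translations have full rank. Such a group is the affine Weyl group of a reduced root system \cite[VI, \S2, Prop.~8]{bo}.

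The mirrors of $\cW$ are the hyperplanes $\al=2\pi\ii l$. This gives \eqref{affroot}, and $hm\in\Q$ follows from \eqref{discrete} with $v=2\pi\ii\al^\vee$. In a Coxeter group each conjugacy class of reflections has its own sign character, so a generating set of reflections meets every class. Since $\Phi$ is stable under $\cW$, all the pairs $(\al,l)$ occur.
\end{proof}

Let $t(u,\la)\in\T$ be the image of $\xi(u,\la)$. By \eqref{curve} and \eqref{affroot} it is algebraic over $\cM(\la)$. The functions $\chi_i(t)$ are single-valued in $\la$ and bounded near the points $u_j$. Hence they are polynomials in $\la$. At infinity we have a Puiseux expansion
\[
t=\la^\nu\,(t_\infty+o(1)),\qquad t_\infty\in\T,
\]
where the rational coweight $\nu$ is the same for generic $u$. We choose the simple roots so that $\nu$ is dominant.

\begin{lemma}\label{count}
We have $\nu_i>0$ for all $i$, and $2\rho(\nu)\leq n$.
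\end{lemma}

\begin{proof}
Fix a very general $u$, so that distinct elements of the countable set $\Phi$ are distinct nonconstant functions of $\la$. If $\nu$ vanished on an irreducible component of $R$, the corresponding algebraic functions $e^\al(t)$ would have no poles and would be constant. Hence all the $\nu_i$ are positive.

For a very general $\ka\in\C$ we count the pairs $(\la,\varphi)$ with $\varphi\in\Phi$ and $\varphi(u,\la)=\ka$, a branch of $\xi$ being chosen at each $\la$. Two distinct elements of $\Phi$ agree at only countably many points, so distinct pairs have distinct $\la$. By \eqref{curve} there are at most $n$ pairs.

Consider an orbit $W\al\subset R$, and let $\delta>0$ generate $\al(Q^\vee)$. The affine roots $\beta-2\pi\ii l$ with $\beta\in W\al$ fall into $\delta$ orbits of $\cW$, labelled by $l$ modulo $\delta$. For each of these orbits choose a multiple, with factor $m$, that lies in $\Phi$. Its contribution to the count is the number of solutions $(\la,\beta)$, $\beta\in W\al$, of
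\[
e^{\beta/\delta}\big(t(u,\la)\big)=\exp\frac{\ka/m+2\pi\ii l}{\delta}.
\]
The pairs $(\la,\beta)$ form a finite branched covering of the $\la$-line. As $\beta/\delta$ is a weight, the left side is a rational function on this covering. It is nonconstant on every component and has poles only over $\la=\infty$. So its degree is $\delta^{-1}\sum_{\beta\in W\al}\max(\beta(\nu),0)$. Summing over all the orbits of $\cW$, we find at least $\sum_{\beta>0}\beta(\nu)=2\rho(\nu)$ pairs.
\end{proof}

\begin{prop}\label{nec}
The root system $R$ is irreducible, $\nu$ is admissible, and $M$ is locally isomorphic to $M(R,\nu)$ up to a constant factor in the metric. If the central invariants are all equal, then $R$ is simply laced.
\end{prop}

\begin{proof}
The polynomial $\chi_i(t)$ has degree at most $\nu_i$. For $k\notin J$ its degree is exactly $\nu_k$, by \eqref{mono}. So Lemma \ref{frac} applies. Let $\psi$ be the map that sends $u$ to the $\sum(\lfloor\nu_i\rfloor+1)$ coefficients of these polynomials.

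Since $\ka_j$ vanishes at $\la=u_j$, all the $u_j$ are zeros of the nonzero polynomial $\Delta(\chi(t))$. Hence $\psi$ has finite fibres. Together with Lemmas \ref{frac} and \ref{count} this gives
\begin{equation}\label{squeeze}
2\sum_i\lfloor\nu_i\rfloor+r-s\ \leq\ n\ \leq\ \sum_i\lfloor\nu_i\rfloor+r .
\end{equation}
Thus $\sum\lfloor\nu_i\rfloor\leq s$. But $s$ of the numbers $\nu_i$ are positive integers. So these are equal to $1$, the others are less than $1$, and $n=r+s$. This means that $\chi(t)$ is a line \eqref{lines} and that $\psi$ is generically a local isomorphism onto the space of such lines. The polynomial $\Delta(a-\la b)$ has degree at most $2\rho(\nu)=n$, so its zeros are exactly the $u_j$.

Write $\ka_j=m(\al-2\pi\ii l)$, and evaluate $\langle\al,\al\rangle$ in the limit $\la\to u_j$. We get
\begin{equation}\label{fj}
f_j=-\frac1{4\langle\al,\al\rangle}\lim_{\la\to u_j}\frac{(e^\al(t)-1)^2}{\la-u_j}.
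\end{equation}
Both $u_j$ and $f_j$ depend only on those $a_i,b_i$ that belong to the irreducible component of $\al$. A decomposition of $R$ would therefore decompose $M$, so $R$ is irreducible. The $W$-invariant form $\langle\,,\rangle$ is then a multiple of $(\,,)$, and \eqref{fj} is a constant multiple of \eqref{metric}. The canonical coordinates and the metric determine the Frobenius structure.

If the $c_i$ are equal, then $m^2(\al,\al)$ has the same value for all the elements \eqref{affroot}. Since $hm\in\Q$, the ratio of the squared lengths of two roots is the square of a rational number. It cannot be $2$ or $3$.
\end{proof}

\section{The Hamiltonian formulation}

We now start from an admissible pair $(R,\nu)$ and construct a lattice. We obtain a Poisson pencil from a $q$-deformed $\cW$-algebra, make it local by a change of variables, and then produce a sequence of local Hamiltonians.

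Take dependent variables $Y_1,\dots,Y_r$. A second subscript will denote a shift, as in $Y_{i,m}=\La^mY_i$. Put $d_i=(\al_i,\al_i)/2$ and $[m]=(\La^m-\La^{-m})/(\La-\La^{-1})$. Define a matrix $K$ by
\[
K_{ii}=\La^{d_i}+\La^{-d_i},\qquad K_{ij}=[\al_i(\al_j^\vee)]\quad(i\neq j),
\]
and set
\[
\log A_i=\sum_jK_{ij}\log Y_j,\qquad Z_i=Y_i\,(1+A_{i,d_i}^{-1}).
\]
Let $\cY$ be the ring of Laurent polynomials in the $Y_{i,m}$. Let $\cK_i\subset\cY$ be the subring generated by the $Z_{i,m}$ and by the $Y_{j,m}^{\pm1}$ with $j\neq i$. We need the following result, which we state for spectral parameters in $q^\Z$.

\begin{thm}[{\cite{fr99}, \cite[Sections 4--6]{fm}}]\label{FM}
The ring $\bigcap_i\cK_i$ is freely generated by the shifts $T_{i,m}$ of the $q$-characters $T_1,\dots,T_r$ of the fundamental representations of the quantum affine algebra. The quotient $T_i/Y_i$ is a polynomial in the $A_{j,m}^{-1}$ with constant term $1$. The substitution $Y_{j,m}=e^{\om_j}$ turns $T_i$ into a $W$-invariant function.
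\end{thm}

From now on we take these invariant functions as the $\chi_i$. We define Laurent monomials $X_j$ in the $T_{i,m}$ by $\log X=-K\log T$.

Following \cite{fr98}, we give the variables $\log Y_i$ the constant Hamiltonian operator
\[
\Omega=-K^{-1}\diag(\La^{d_i}-\La^{-d_i}),\qquad \Omega_{ij}=-2(\om_i,\om_j)\,\ep\pa_x+O(\ep^3).
\]
It is skew-adjoint because $K\diag(\La^{d_i}-\La^{-d_i})$ is a symmetric matrix. We write $\{F,G\}$ for the operator $F'\Omega G'^*$, where the prime is the linearization with respect to $\log Y$.

\begin{prop}\label{Walg}
We have
\begin{equation}\label{Pi}
\{T_i,T_j\}=\Pi_{ij}(T):=T_i\Big(\Omega_{ij}+\sum_mq_{ij}^m\La^m\Big)T_j ,
\end{equation}
where the sum is finite and the $q_{ij}^m$ are polynomials in the shifts of the $X_l$. The operator $\Pi$ is Hamiltonian.
\end{prop}

\begin{proof}
Grade $\cY$ by the group of monomials in the $Y_{i,m}$ modulo monomials in the $A_{i,m}$. For homogeneous $F$ and $G$, with degrees represented by monomials $\mu$ and $\mu'$, put
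\[
\{F,G\}^\circ=\{F,G\}-F\{\log\mu,\log\mu'\}G .
\]
Since $K\Omega$ is a Laurent polynomial in $\La$, this is a difference operator of finite order.

We claim that its coefficients lie in $\cK_l$ whenever $F,G\in\cK_l$. This property does not depend on the choice of $\mu$ and $\mu'$. By the Leibniz rule it is enough to check it on generators. The only case in which $\{\,,\}^\circ$ does not vanish is that of $Z_l$ with itself. Put $\La_l=\La^{2d_l}$ and $U=A_{l,d_l}^{-1}$. Then
\[
\{\log U,\log Y_j\}=\delta_{jl}(\La_l-1),\qquad\{\log U,\log U\}=\La_l^{-1}-\La_l .
\]
With $\mu=\mu'=Y_l$ these formulas give
\[
\{Z_l,Z_l\}^\circ=N_l\La_l-\La_l^{-1}N_l,\qquad N_l=Y_l\,Y_{l,2d_l}\,U .
\]
The monomial $N_l$ contains no shift of $Y_l$, and the claim follows.

By Theorem \ref{FM} the coefficient of $\La^m$ in $\{T_i,T_j\}-T_i\Omega_{ij}T_j$ is thus a polynomial in the shifts of the $T_l$. As an element of $\cY$, it is $Y_iY_{j,m}$ times a polynomial in the $A^{-1}$. Order monomials by declaring that multiplication by an $A^{-1}$ lowers them. The leading term of a maximal monomial in the $T$ cannot cancel. Hence every monomial in the $T$ that occurs is $T_iT_{j,m}$ times a product of shifts of the $X_l$, which proves \eqref{Pi}.

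Near a regular point of $\T$ the map $Y\mapsto T$ is a Miura transformation. This gives the Jacobi identity for $\Pi$.
\end{proof}

Give $T_i$ the \emph{weight} $\nu_i$. Then $X_l$ has weight $-\al_l(\nu)\leq0$, so the terms of $\Pi_{ij}$ have weight at most $\nu_i+\nu_j$. By the \emph{$S$-degree} of a term we mean its degree in the $T_l$ with $l\in S$. Admissibility implies that the $S$-degree is at most two. It equals two only if $i,j\in S$ and no other variables occur. Let $\Theta=(\Theta_{ij})_{i,j\in S}$ be the part of $\Pi$ of $S$-degree two, extended by zero when necessary.

\begin{prop}\label{pencil}
In the variables $(a,b)$ of \eqref{lines}, the operator
\begin{equation}\label{Pla}
P_\la=\begin{pmatrix}\Pi(a-\la b)-\la^2\Theta(b)&-\la\Theta(b)\\-\la\Theta(b)&-\Theta(b)\end{pmatrix}
\end{equation}
has the form $P_2-\la P_1$ and is Hamiltonian for every $\la$.
\end{prop}

\begin{proof}
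The terms in $\la^2$ cancel by the definition of $\Theta$. Consider the Jacobi identity of $\Pi$ for three indices in $S$. A term of $\Pi_{ij}$ of $S$-degree at most one contributes to $\{\{T_i,T_j\},T_k\}$ only in $S$-degree at most two. So the part of $S$-degree three is the Jacobi identity of $\Theta$. Finally, in the variables $T=a-\la b$ and $b$, the operator \eqref{Pla} is the direct sum of $\Pi(T)$ and $-\Theta(b)$.
\end{proof}

The nonlocal terms can be removed by passing to ratios, as in the lattice $\cW$-algebras of \cite{bc}. Put $\tilde a_i=b_i$ for $i\in S$ and $\tilde a_i=a_i$ otherwise, and define
\begin{equation}\label{wv}
w_l=a_l/b_l\quad(l\in S),\qquad v_j=X_j(\tilde a)\quad(j=1,\dots,r).
\end{equation}
At generic points this is a Miura transformation, because $K$ reduces to the Cartan matrix at $\ep=0$. The substitution $a\mapsto a-\la b$ fixes $v$ and sends $w_l$ to $w_l-\la$.

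\begin{prop}\label{local}
In the variables $(w,v)$ the entries of $P_1$ and $P_2$ are difference operators of finite order. Their coefficients are polynomials in the shifts of $w$ and $v$.
\end{prop}

\begin{proof}
Consider $P_2=\Pi(a)\oplus(-\Theta(b))$ in the variables $\log a$ and $\log b$. It is the sum of the constant operator $\Omega\oplus(-\Omega|_{S\times S})$ and of an operator of finite order. The coefficients of the latter are polynomials in the shifts of $X(a)$ and $X(\tilde a)=v$, and $X_j(a)$ is $v_j$ times a Laurent monomial in the shifts of $w$.

The constant operator contributes zero to the brackets of the $\log w_l$ with each other. It contributes operators of finite order to the brackets of $\log X(a)=-K\log a$ with any variable, since $K\Omega$ has finite order. Hence in the variables $(w,v)$ the operator $P_2$ has finite order, with coefficients polynomial in $v$ and Laurent in $w$. The substitution $w\mapsto w-\la$ turns it into $P_\la$, which is linear in $\la$. So no negative powers of $w$ occur, and the statement holds for $P_1$ too.
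\end{proof}

\begin{exam}
For $A_1$ we have $T=Y+(\La^2Y)^{-1}$, $\Pi=T\Omega T+\La^2-\La^{-2}$ and $\Theta=b\,\Omega\,b$. In the variables $(w,v)$,
\[
P_2=\begin{pmatrix}\La v\La-\La^{-1}v\La^{-1}&w(\La-\La^{-1})v\\ v(\La-\La^{-1})w&v(\La^2-\La^{-2})v\end{pmatrix}.
\]
This is the second Toda bracket with step $2\ep$, for $u_0=w$ and $u_{-1}=\La^{-1}v$.
\end{exam}

We turn to the Hamiltonians. Fix $k\notin J$. Let $\cR$ be the completion, by total degree, of the ring of polynomials in the $A_{j,m}^{-1}$. Since $X_j=A_j^{-1}(1+\cdots)$, its elements can also be written as series in the $X_{j,m}$. In particular
\[
\log Y_k=\log T_k+\theta(X),\qquad\theta\in\cR .
\]

\begin{prop}\label{ham}
The substitution $T=a-\la b$ gives a well defined series
\begin{equation}\label{cas}
\log T_k+\theta(X)=\log(-\la b_k)+\sum_{p\geq1}h_p\la^{-p},
\end{equation}
whose coefficients $h_p$ are polynomials in the shifts of $w$ and $v$. The functionals $H_p=\int h_p\,dx$ satisfy $P_2\,\delta H_p=P_1\,\delta H_{p+1}$.
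\end{prop}

\begin{proof}
Call a monomial in the $X$ \emph{good} if, written in the $T$, it contains no negative power of any $T_{j,m}$ with $j\neq k$. We first show that $\theta$ contains only good monomials.

For $j\neq k$ let $\cR_j$ be the closure in $\cR$ of the set of polynomials in the $A^{-1}$ that lie in $\cK_j$. The ring $\cK_j$ has a basis obtained by replacing $Y_j$ with $Z_j$ in the monomials free of negative powers of the $Y_{j,m}$. This replacement only adds terms of higher degree in the $A^{-1}$. So the terms of lowest degree of an element of $\cR_j$ contain no negative powers of the $Y_{j,m}$.

The ring $\cR_j$ contains the shifts of $T_k/Y_k$, their inverses and their logarithms. Hence it contains $\theta$ and all good monomials. It follows that the lowest terms of $\theta$ are the leading terms of good monomials. We subtract these and repeat the argument.

Consider a good monomial of degree $m_l$ in the shifts of $X_l$. Then $\sum_lm_l\,\al_l(\al_j^\vee)\leq0$ for $j\neq k$. Inverse Cartan matrices have nonnegative entries, so all the $m_l$ are bounded by a constant times $m_k$. Thus $\theta$ has finitely many terms for each value of $m_k$, and none with $m_k=0$.

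After the substitution, the degree in $\la$ of a monomial is its $S$-degree. For a good monomial this is at most its weight, and so at most $-m_k\al_k(\nu)$. Moreover $X_j(a-\la b)$ is $v_j$ times a Laurent monomial in the shifts of the $w_l-\la$. This proves \eqref{cas}.

Since $\Omega$ annihilates constants, $\int\log Y_k\,dx$ is a Casimir. So $\Pi$ annihilates the variational derivative of $\int(\log T_k+\theta)\,dx$. This identity holds separately in each degree in $X$, and therefore it survives the substitution. The integral of \eqref{cas} is then a Casimir of $P_\la$, which is the stated recursion.
\end{proof}

By Propositions \ref{local} and \ref{ham}, the equations
\begin{equation}\label{lattice}
\ep\,\frac{\pa}{\pa t_p}\binom wv=P_2\,\delta H_p=P_1\,\delta H_{p+1}\qquad(p\geq1)
\end{equation}
are polynomial differential-difference equations that preserve $P_1$ and $P_2$.

\section{The dispersionless limit}

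It remains to identify the leading term of \eqref{Pla} with the flat pencil of $M(R,\nu)$ and to compute the central invariants. We then complete the proof of Theorem \ref{main}.

The leading term of $\Pi$ is the hydrodynamic operator of the contravariant metric $-2(d\chi_i,d\chi_j)$. The Jacobian of the $\chi_i$ with respect to the $\om_i$ is the Weyl denominator $e^\rho\prod_{\al>0}(1-e^{-\al})$. So the determinant of this metric is a nonzero multiple of $\Delta$.

\begin{lemma}\label{generic}
For generic $b$ the metric of $\Theta(b)$ is nondegenerate, and $\Delta(a-\la b)$ has degree exactly $n=r+s$ in $\la$ for every $a$. For generic $(a,b)$ its zeros are simple. If $l\in S$ and $k\notin J$, the $(l,k)$ entry of the metric of $\Theta(b)$ is $-2(\om_l,\om_k)b_lb_k$.
\end{lemma}

\begin{proof}
Passing to leading terms, we see that the Jacobian of the $\chi_i^0$ is $e^\rho\prod(1-e^{-\al})$, where the product is over the positive roots of $R_J$.

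Let $\nu'$ be the coweight of $R_J$ from the proof of Lemma \ref{frac}. Translation by $\nu'$ permutes the alcoves of $R_J$. So it sends the barycentre $x_0$ of an alcove to a point equivalent to $x_0$ under the affine Weyl group of $R_J$. Thus $t_0=\exp(2\pi\ii x_0)$ is regular for $R_J$, and $e^{2\pi\ii\nu}t_0\in W_Jt_0$. The functions $\chi_i^0$ are $W_J$-invariant and satisfy $\chi_i^0(e^{2\pi\ii\nu}t)=e^{2\pi\ii\nu_i}\chi_i^0(t)$. Hence $\chi_i^0(t_0)=0$ for $i\notin S$.

By the inverse function theorem, every $b$ in some open subset of $\C^S$ equals $\chi^0(t_b)$, with $t_b$ close to $t_0$. For the same reason, for any $a$ the line $a-\la b$ has a lift
\[
t(\la)=(-\la)^\nu(t_b+o(1)),\qquad\la\to\infty .
\]
So $\Delta(a-\la b)$ has degree $2\rho(\nu)=n$, with a nonzero leading coefficient that depends only on $b$.

Along the line, $(-\la)^{-\nu_i-\nu_j}(d\chi_i,d\chi_j)$ tends to $(d\chi_i^0,d\chi_j^0)(t_b)$, which is a nondegenerate matrix. Since $(d\chi_i,d\chi_j)$ is a polynomial in $\la$, the limit vanishes when $i\in S$ and $j\notin S$. The block with $i,j\in S$ is therefore nondegenerate, and the metric of $\Theta(b)$ is $-2$ times this block.

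For $k\notin J$ every exponent $\mu$ of $\chi_l^0$ satisfies $(\mu,\om_k)=(\om_l,\om_k)$. Together with \eqref{mono} this gives the formula for the $(l,k)$ entry. All these statements are algebraic in $b$, so they hold for generic $b$.

Finally, $\prod_{\al\in R}(1-e^\al)$ vanishes to order two along each component of its divisor, and $\T\to\T/W$ has ramification index two there. So the hypersurface $\Delta=0$ is reduced. By Sard's theorem a generic line of direction $b$ meets it transversally.
\end{proof}

\begin{prop}\label{limit}
The space $M(R,\nu)$ is an irreducible semisimple Frobenius manifold of charge $1$, and \eqref{Pla} is a deformation of it. The central invariants are
\[
c_j=\frac{(\al,\al)}{24},
\]
where $\al$ is the root attached to $u_j$ in Definition \ref{defM}. The group $\cW$ of Section 4 is the affine Weyl group of $R$.
\end{prop}

\begin{proof}
Let $g_\la$ be the metric of \eqref{Pla}. By Lemma \ref{generic}, its determinant is $\Delta(a-\la b)$ times a nonzero function of $b$, and it has $n$ simple zeros $u_j$. In particular the metric of $P_1$ is nondegenerate. The fields
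\[
e=\sum_{l\in S}b_l\frac\pa{\pa a_l},\qquad E=-\sum_{l\in S}b_l\frac\pa{\pa b_l}
\]
satisfy $e(u_j)=1$ and $E(u_j)=u_j$. When the eigenvalues of a flat pencil are distinct and nonconstant, they are local coordinates in which both metrics are diagonal \cite{fe}. So $g_\la=\diag((u_j-\la)/f_j)$ for some flat metric $\eta=\sum f_j\,du_j^2$.

The flow of $e$ shifts $\la$ in \eqref{Pla}, so it preserves $P_1$, and $e(f_j)=0$. The flow of $E$ preserves $P_2$, because $\Theta$ is quadratic, so $E(f_j)=-f_j$. Now put
\[
\tau=-\sum_{k\notin J}\frac{\al_k(\nu)}{(\al_k,\al_k)}\log b_k .
\]
By \eqref{Pla} and Lemma \ref{generic}, the $\eta$-gradient of $\tau$ is
\[
\sum_{l\in S}\sum_{k\notin J}\frac{2(\om_l,\om_k)\,\al_k(\nu)}{(\al_k,\al_k)}\,b_l\frac\pa{\pa a_l}=\sum_{l\in S}\nu_l\,b_l\frac\pa{\pa a_l}=e .
\]
Hence $f_j=\pa_j\tau$, and \eqref{egorov} holds with $d=1$.

We next compute the roots \eqref{roots}. At the point $T=\chi(t)$ the symbol of $\Pi$ is $\sigma_T(\ka)\,\Omega\,\sigma_T(-\ka)^{\top}$, where $\sigma_T$ is the symbol of $T'$ and $\La=e^\ka$. All the $T_l$ lie in $\cK_i$, so they depend on $Y_i$ only through $Z_i$. The symbol of the linearization of $Z_i$ with respect to $\log Y_i$ is
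\[
e^{\om_i}\big(1-e^{-\al_i}e^{2d_i\ka}\big).
\]
The $i$-th column of $\sigma_T$ therefore vanishes when $e^{2d_i\ka}=e^{\al_i}(t)$, and then the symbol of $P_\la$ is degenerate.

Near $\la=u_j$ choose the lift $t(\la)$ so that the root $\al$ attached to $u_j$ is simple. We conclude that
\begin{equation}\label{kappa}
\ka_j=\pm\frac{\log e^\al(t(\la))}{(\al,\al)} .
\end{equation}
Since $g_\la(d\al,d\al)=-2(\al,\al)$, Proposition \ref{periods} gives $c_j=(\al,\al)/24$. Formula \eqref{fj} then shows that $f_j$ is given by \eqref{metric}.

For generic $b$, projection along $b$ is a finite map on the hypersurface $\Delta=0$. By the Zariski--van Kampen theorem, loops in a generic line of direction $b$ generate the fundamental group of the complement of this hypersurface. The complement of the mirrors in $\h$ is a connected covering of it, with group $W\ltimes2\pi\ii Q^\vee$. So the monodromy of the periods \eqref{kappa} is the whole affine Weyl group. On a reducible manifold these periods would split into two mutually orthogonal families, which is impossible because $R$ is irreducible.
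\end{proof}

\begin{lemma}\label{nonzero}
Infinitely many of the equations \eqref{lattice} have nonzero dispersionless limit.
\end{lemma}

\begin{proof}
Set $\ep=0$. The limit of the $p$-th equation vanishes only if $h_p$ is a flat function of $g_0$. Flat functions form a space of finite dimension, and $E(h_p)=p\,h_p$. So it suffices to show that infinitely many $h_p$ are nonzero.

The exponential of \eqref{cas} is a root of $\prod_{\mu\in W\om_k}(z-e^\mu)$. Along the line this is a monic polynomial in $z$ over $\C[\la]$, with constant term $\pm1$. Suppose that only finitely many $h_p$ are nonzero. The exponential of a nonconstant polynomial in $\la^{-1}$ is not algebraic, so all the $h_p$ vanish. Then $z=-\la b_k$ is a root, which is impossible at $\la=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{rational} and \ref{nec}, each of (i) and (ii) implies (iii) and the constancy of the central invariants. For the topological deformation they also imply that $R$ is simply laced.

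Conversely, \eqref{Pla} is a dispersive deformation of $M(R,\nu)$ by Proposition \ref{limit}. It is a polynomial lattice pencil by Proposition \ref{local}, and it has infinitely many polynomial lattice flows by Lemma \ref{nonzero}. A constant factor in the metric is absorbed by rescaling the pencil.

If $R$ is simply laced, the central invariants are equal. The substitution $\ep\mapsto h\ep$, followed by division of the pencil by $h$, multiplies them by $h^2$ and changes only the step of the lattice. So we can make them equal to $1/24$, and the pencil is then Miura equivalent to the topological deformation.
\end{proof}

\begin{corol}
Let $M$ be as in Theorem \ref{main}. If its charge is different from $1$, no dispersive deformation of $M$ has a lattice flow. If $M=M(R,\nu)$ with $R$ of type $B$, $C$, $F$ or $G$, then $M$ is the limit of a bihamiltonian lattice, but its Dubrovin--Zhang hierarchy contains no lattice flow.
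\end{corol}

\begin{proof}
All the manifolds $M(R,\nu)$ have charge $1$. The reflection group $\cW$ depends only on $M$. For $M(R,\nu)$ it is the affine Weyl group of $R$, by Proposition \ref{limit}. A lattice flow of the topological deformation would force it to be simply laced, by Proposition \ref{nec}.
\end{proof}

\end{document}
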